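\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\oD}{\overline D}
\newcommand{\oW}{\overline W}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Contraction and the optimal invariance principle]{Contraction and the optimal almost sure invariance principle for sequences of Ruelle expanding maps}
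\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37D35, 60F17. Secondary: 37A50, 37C30, 37H05}
\keywords{Non-autonomous dynamical systems, Ruelle operators, Vaserstein distance, Koml\'os--Major--Tusn\'ady approximation}

\begin{abstract}
We give a necessary and sufficient condition for the quotients of Ruelle operators of a semigroup of expanding maps on a Polish space to contract the Vaserstein distance. Under this condition, we prove that along every sequence of maps the Birkhoff sums of H\"older observables stay within $O(\log s_n)$ of a Gaussian random walk, where $s_n^2$ is their variance. The error has exponential tails, no growth rate is imposed on $s_n$, and the order $\log s_n$ is optimal. This sharpens the contraction theorem and the invariance principle of Stadlbauer, Varandas and Zhang, and improves the rate $o(s_n^{1/2+\varepsilon})$ of Dolgopyat and Hafouta. The same method proves the conjecture of Cuny, Dedecker, Korepanov and Merlev\`ede that the rate $O(\log n)$ holds for the doubling map and for all non-uniformly expanding maps with exponential tails.
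\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

We study arbitrary compositions of finitely many Ruelle expanding maps of a complete and separable metric space. Stadlbauer, Varandas and Zhang \cite{SVZ} built a thermodynamic formalism for these systems on a single estimate, their Theorem A. It says that certain quotients of Ruelle operators contract a Vaserstein distance, provided that the maps are jointly topologically mixing and finitely aperiodic. Other sufficient conditions for exponential convergence are known for compact spaces \cite{CH,HK} and for some random countable shifts \cite{MU}. From the contraction, Theorem B of \cite{SVZ} derives an almost sure invariance principle with error $o(\sqrt{s_n^2\log\log s_n^2})$, where $s_n^2$ is the variance of the $n$-th Birkhoff sum. That theorem assumes in addition that $\sum s_n^{-4}<\infty$ and that the maps are uniformly locally Lipschitz. In this paper we determine exactly when the contraction holds, and show that it implies the invariance principle with the best possible error.

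\smallskip
The benchmark for this error is the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}, which gives $O(\log n)$ for i.i.d.\ variables with an exponential moment. Merlev\`ede and Rio \cite{MR} extended it to bounded functionals of geometrically ergodic Markov chains, which have regeneration times. For H\"older observables of expanding maps less was known. Building on \cite{BLW}, Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM} obtained $O((\log n)^2)$ for the iterates of a single map. They conjectured the rate $O(\log n)$, a question they left open even for the doubling map. For sequences of maps, the best rate that we know of is $o(s_n^{1/2+\varepsilon})$, proved by Dolgopyat and Hafouta \cite{DH} after earlier work in \cite{HNTV}.

\smallskip
We now state the results, leaving some definitions to Section~\ref{sec:setting}. Let $\cW$ be a finite alphabet. For $i\in\cW$, let $T_i$ be a continuous, surjective and $(a,\lambda)$-Ruelle expanding map of the complete and separable metric space $(X,d)$, and let $\varphi_i$ be an $\alpha$-H\"older and summable potential. A finite word $v$ determines a composition $T_v$ and a Ruelle operator $L_v$, and the quotients in question are
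\[
\bbP_u^v(f):=\frac{L_v(f\cdot L_u\one)}{L_{uv}\one}.
\]
We write $\oD$ and $\oW$ for the Lipschitz constant and the Vaserstein distance associated with the metric \eqref{eq:dstar}.

\begin{maintheorem}\label{thm:A}
The following are equivalent.
\begin{enumerate}[label={\rm(\roman*)}]
\item There exist $n_0\in\mathbb N$ and $s\in(0,1)$ such that
\[
\oW({\bbP_u^v}^*\nu_1,{\bbP_u^v}^*\nu_2)\le s^{|v|}\,\oW(\nu_1,\nu_2),\qquad
\oD(\bbP_u^vf)\le s^{|v|}\,\oD(f)
\]
for all finite words $u,v$ with $|v|\ge n_0$, all probability measures $\nu_1,\nu_2$ and all $f$ with $\oD(f)<\infty$.
\item There exist $n\in\mathbb N$ and $\delta>0$ such that, for every finite word $u$ and every $w\in\cW^n$, some ball $U$ of radius $a/2$ satisfies $\inf_X\bbP_u^w(\one_U)\ge\delta$.
\end{enumerate}
If $\inf_XL_i\one>0$ for all $i\in\cW$, for instance if $X$ is bounded, they are also equivalent to the following.
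\begin{enumerate}[label={\rm(\roman*)},start=3]
\item The ratio $\sup_XL_v\one/\inf_XL_v\one$ is bounded uniformly in $v$, and there exists $n$ such that, for every $w\in\cW^n$, some ball $U$ of radius $a/2$ satisfies $\inf_XL_w(\one_U)>0$.
\end{enumerate}
\end{maintheorem}

Statement (i) is the conclusion of \cite[Theorem A]{SVZ}. Example~\ref{ex} uses the criterion to show that neither topological mixing nor finite aperiodicity is necessary for it. Under (i), every infinite word $\omega$, with initial words $[\omega]_n$, has a conformal measure $\mu_\omega:=\lim_n(\bbP_\emptyset^{[\omega]_n})^*\nu$, which does not depend on $\nu$. Our principal result concerns these measures.

\begin{maintheorem}\label{thm:B}
Suppose that condition {\rm(i)} or {\rm(ii)} of Theorem~\ref{thm:A} holds. For every $F>0$ there exist $c,C>0$ with the following property. Let $\omega$ be an infinite word and let $f_k\in\cH_\alpha$ be real functions with $\|f_k\|\le F$ and $\int f_k\circ T_{[\omega]_k}\,d\mu_\omega=0$. Set
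\[
S_n:=\sum_{k<n}f_k\circ T_{[\omega]_k},\qquad s_n^2:=\int S_n^2\,d\mu_\omega .
\]
Then an extension of $(X,\mu_\omega)$ carries independent centred Gaussian variables $(Z_k)$ such that, for all $n$,
\begin{equation}\label{eq:main}
0\le s_n^2-\sum_{k<n}\E Z_k^2\le C,\qquad
\E\exp\Big(c\max_{l\le n}\Big|S_l-\sum_{k<l}Z_k\Big|\Big)\le 2+s_n^2 .
\end{equation}
If $(s_n)$ is unbounded, then moreover
\begin{equation}\label{eq:as}
\max_{l\le n}\Big|S_l-\sum_{k<l}Z_k\Big|=O(\log s_n)\quad\text{a.s.}
\end{equation}
\end{maintheorem}

By \eqref{eq:main}, the error exceeds $c^{-1}(\log(2+s_n^2)+x)$ with probability at most $e^{-x}$, for all $x>0$. This is the form of the inequality in \cite{KMT}, and the constants do not depend on $\omega$. Whenever $\limsup s_n^2/n>0$, the $O$ in \eqref{eq:as} cannot be replaced by $o$ (Proposition~\ref{prop:optimal}).

\smallskip
Theorem~\ref{thm:B} is an instance of a general criterion. By a \emph{sequential system} we mean standard Borel probability spaces $(X_k,\mu_k)_{k\ge0}$ together with measure preserving maps $X_k\to X_{k+1}$ and bounded measurable functions $f_k:X_k\to\bbR$. We write $(x_k)$ for the orbit of a $\mu_0$-distributed point and put $S_n:=\sum_{k<n}f_k(x_k)$. Every sequence of bounded random variables has this form: take for $x_k$ the tail of the sequence.

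\begin{maintheorem}\label{thm:C}
Consider a sequential system with $\int f_k\,d\mu_k=0$ and $|f_k|\le A$, and set $s_n^2:=\E S_n^2$. Suppose that
\begin{equation}\label{eq:H}
\big|\E(e^{zS_n}\mid x_n)\big|\le A\,\big|\E e^{zS_n}\big|\quad\text{a.s.}
\end{equation}
for all $n$ and all $z\in\mathbb C$ with $|z|\le1/A$. Then an extension of $(X_0,\mu_0)$ carries independent centred Gaussian variables satisfying \eqref{eq:main}, with $c$ and $C$ depending only on $A$. They also satisfy \eqref{eq:as} if $(s_n)$ is unbounded.
\end{maintheorem}

The construction behind Theorem~\ref{thm:C} tolerates some non-uniformity, and this settles the conjecture in \cite[Remark 1.7]{CDKM}.

\begin{maintheorem}\label{thm:D}
Let $T$ be a non-uniformly expanding map whose return time has an exponential tail, with invariant measure $\mu$ as in Section~\ref{sec:tower}. Let $f$ be H\"older continuous with $\int f\,d\mu=0$, and set $S_n:=\sum_{k<n}f\circ T^k$ and $\sigma^2:=\lim n^{-1}\int S_n^2\,d\mu$. Then an extension of the probability space carries a standard Brownian motion $B$ with
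\[
S_n=B(\sigma^2n)+O(\log n)\quad\text{a.s.}
\]
\end{maintheorem}

The idea is to make the Birkhoff sums cohomologous to sums of \emph{independent} variables by means of a random transfer function. For a single map, let $h_z$ and $e^{\Lambda(z)}$ be the leading eigenfunction and eigenvalue of the transfer operator twisted by $e^{zf}$. Suppose that, given $x$, a variable $\eta$ had Laplace transform $e^{mz^2/2}h_z(x)$. The eigenvalue equation would then say that, given $T^lx$, the sum $\eta+S_l(x)$ is distributed as $\eta'+\xi$. Here $\eta'$ is attached to $T^lx$ as $\eta$ is to $x$, and $\xi$ is independent of $(T^lx,\eta')$ with Laplace transform $e^{l\Lambda(z)}$. Such variables need not exist, but for $l\asymp m$ they exist up to an error $e^{-cm}$, and $\eta$ can be taken of size $O(m)$. We choose $m$ logarithmic in the variance and apply a theorem of G\"otze and Zaitsev \cite{GZ} to the resulting independent variables.

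The coupling is an approximate intertwining, in the spirit of \cite{DF,RP}. Smoothing by auxiliary variables, so that only small frequencies matter, was used for invariance principles by Gou\"ezel \cite{G}.

\section{Ruelle expanding maps and their operators}\label{sec:setting}

We use the framework of \cite{SVZ}. Let $a>0$ and $\lambda\in(0,1)$. A map $T$ is \emph{$(a,\lambda)$-Ruelle expanding} if, whenever $T\tilde x=x$ and $d(x,y)<a$, exactly one preimage $\tilde y$ of $y$ satisfies $d(\tilde x,\tilde y)<a$, and this preimage satisfies $d(\tilde x,\tilde y)\le\lambda d(x,y)$. For $v=i_1\dots i_n$ put $|v|:=n$ and
\[
T_v:=T_{i_n}\circ\dots\circ T_{i_1},\quad
\varphi_v:=\sum_{j=1}^n\varphi_{i_j}\circ T_{i_1\dots i_{j-1}},\quad
L_vf(x):=\sum_{T_vy=x}e^{\varphi_v(y)}f(y).
\]
The empty word is allowed and acts as the identity. The assumptions on $\varphi_i$ are that its $\alpha$-H\"older constant $D_\alpha(\varphi_i)$ is finite, where $\alpha\in(0,1]$, and that it is \emph{summable}, meaning that $L_i\one$ is bounded. One has
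\begin{equation}\label{eq:iter}
L_vL_u=L_{uv},\qquad \bbP_u^v\one=\one,\qquad \bbP_{uv}^w\bbP_u^v=\bbP_u^{vw}.
\end{equation}

If $d(x,y)<a$, the inverse branches give a bijection $\tilde x\mapsto\tilde y$ from $T_v^{-1}x$ to $T_v^{-1}y$. It contracts by $\lambda$ at each step, so that
\begin{equation}\label{eq:dist}
|\varphi_v(\tilde x)-\varphi_v(\tilde y)|\le C_\varphi d(x,y)^\alpha,\qquad
C_\varphi:=\frac{\max_iD_\alpha(\varphi_i)}{1-\lambda^\alpha}.
\end{equation}
We work with the complete metric
\begin{equation}\label{eq:dstar}
d^*:=\min\{1,\Delta d^\alpha\},\qquad\Delta:=\max\{4C_\varphi,a^{-\alpha}\}.
\end{equation}
Let $\oD(f)$ be the $d^*$-Lipschitz constant of $f$; it dominates the oscillation $\osc f$. The bounded $\alpha$-H\"older functions form a Banach algebra $\cH_\alpha$ with norm $\|f\|:=\|f\|_\infty+\oD(f)$, and $L_i\one\in\cH_\alpha$ by \eqref{eq:dist}. By Kantorovich duality,
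\[
\oW(\nu_1,\nu_2)=\sup\{|\nu_1(f)-\nu_2(f)|:\oD(f)\le1\}.
\]
Hence the two estimates in (i) of Theorem~\ref{thm:A} are equivalent. The second extends to complex $f$ by taking real parts of $e^{it}f$. As usual, $x\ll y$ means $x\le Cy$ for a constant $C$.

\begin{lemma}\label{lem:local}
If $\oD(f)\le1$ and $d(x,y)<a$, then for all finite words $u,v$,
\[
|\bbP_u^vf(x)-\bbP_u^vf(y)|\le1-e^{-2C_\varphi d(x,y)^\alpha}+\Delta\lambda^{\alpha|v|}d(x,y)^\alpha .
\]
In particular, $\|\bbP_u^v\|\le3/2$ on $\cH_\alpha$.
\end{lemma}

\begin{proof}
The value $\bbP_u^vf(x)$ is the average of $f\circ T_u$ over $T_{uv}^{-1}x$ with weights $e^{\varphi_{uv}}/L_{uv}\one(x)$. By \eqref{eq:dist}, the weight of $\tilde y$ is at least $e^{-2C_\varphi d(x,y)^\alpha}$ times that of $\tilde x$. We can therefore pair off this proportion of the mass, and paired points satisfy $d(T_u\tilde x,T_u\tilde y)\le\lambda^{|v|}d(x,y)$. On the remaining mass we use $\osc f\le1$. The last assertion follows from $1-e^{-t}\le t$ and $2C_\varphi\le\Delta/2$.
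\end{proof}

\section{A criterion for contraction in the Vaserstein distance}

The sufficiency of (ii) follows the method of Hairer and Mattingly \cite{HM}, as does the proof in \cite{SVZ}. For the necessity, the point is that the limit measures are tight uniformly in the prefix $u$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
\emph{(1) Condition {\rm(ii)} implies {\rm(i)}.} Let $\oD(f)\le1$ and $q:=e^{-2C_\varphi a^\alpha}$. By Lemma~\ref{lem:local} there is $n_1$ such that, for $|v|\ge n_1$,
\[
|\bbP_u^vf(x)-\bbP_u^vf(y)|\le
\begin{cases}\frac34d^*(x,y)&\text{if }d^*(x,y)<1,\\ 1-q/2&\text{if }d(x,y)<a.\end{cases}
\]
Let $|v|\ge n_0:=n_1+n$ and write $v=v'w$ with $|w|=n$. Let $U$ be the ball given by (ii) for $uv'$ and $w$. The function $g:=\bbP_u^{v'}f$ has oscillation at most $1$ on $X$ and at most $1-q/2$ on $U$. Since each measure $(\bbP_{uv'}^w)^*\delta_x$ gives mass at least $\delta$ to $U$,
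\[
\osc\bbP_u^vf=\osc\bbP_{uv'}^wg\le\delta(1-q/2)+1-\delta .
\]
Thus $\oD(\bbP_u^vf)\le t:=\max\{3/4,1-\delta q/2\}$. Splitting $v$ into $\lfloor|v|/n_0\rfloor$ words of length at least $n_0$ and using \eqref{eq:iter} gives (i) with $s=t^{1/(2n_0)}$.

\smallskip
\emph{(2) Condition {\rm(i)} implies {\rm(ii)}.} By (i) and \eqref{eq:iter}, the sequence $(\bbP_u^{[\omega]_l})^*\nu$ is Cauchy for $\oW$. Its limit $\mu_{u,\omega}$ satisfies
\begin{equation}\label{eq:limit}
\|\bbP_u^{[\omega]_l}f-\mu_{u,\omega}(f)\|_\infty\le s^l\,\oD(f),\qquad l\ge n_0 .
\end{equation}
In particular, $\mu_{u,\omega}$ depends continuously on $\omega\in\cW^{\mathbb N}$. By compactness, the positive numbers $\mu_{\emptyset,\omega}(L_i\one)$ are bounded away from $0$. As $L_{iv}\one/L_v\one=\bbP_\emptyset^v(L_i\one)$, it follows from \eqref{eq:limit} that there is $N$ with
\[
\osc\log(L_{iv}\one/L_v\one)\ll s^{|v|}\qquad\text{for }|v|\ge N .
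\]
Adding the letters of $u$ one at a time and summing the geometric series, we find $C$ such that
\begin{equation}\label{eq:ratio}
\osc\log(L_{uv}\one/L_v\one)\le C\qquad\text{for all $u$ and all }|v|\ge N.
\end{equation}
Hence $\bbP_{uv}^wf\le e^C\bbP_v^wf$ for $f\ge0$, and so $\mu_{uv,\omega}\le e^C\mu_{v,\omega}$.

The family $\{\mu_{v,\omega}:|v|\le N,\ \omega\in\cW^{\mathbb N}\}$ is compact and therefore tight. By the last inequality, the family of all $\mu_{u,\omega}$ is tight. Take a compact set which has mass at least $1/2$ for all of them, and cover it by finitely many balls of radius $a/4$. This yields $\delta>0$ such that each $\mu_{u,\omega}$ gives mass at least $2\delta$ to one of these balls, say $U'$. Let $U$ be the concentric ball of radius $a/2$, and choose $f$ with $\one_{U'}\le f\le\one_U$ and $\oD(f)\ll1$. Then \eqref{eq:limit} gives (ii) for large $n$.

\smallskip
\emph{(3) Condition {\rm(iii)}.} Suppose that $\inf L_i\one>0$ for all $i$. Then $\log L_v\one$ is bounded for each $v$. If (i) holds, the first part of (iii) follows from \eqref{eq:ratio} with $|v|=N$, and the second from (ii) with $u=\emptyset$. Conversely, (iii) gives $\bbP_u^w\one_U\gg L_w\one_U/L_w\one\gg1$ uniformly in $u$, which is (ii).
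\end{proof}

\begin{example}\label{ex}
Let $T$ be the shift on one of the spaces below, with $d(x,y)=2^{-\min\{k\ge0:\,x_k\ne y_k\}}$, $a=1$ and $\lambda=1/2$. Let $U$ be the cylinder $[00]$. In both cases $L^2\one_U=\one$ and (iii) holds.

(a) Let $X$ be the renewal shift, consisting of the sequences in $\mathbb N_0$ for which $x_k>0$ implies $x_{k+1}=x_k-1$, and let $\varphi=0$. Then $L^n\one=2^n$. Finite aperiodicity requires $n$ and a finite set $K$ such that every $x$ shares its first $n$ coordinates with a point of $T^{-n}K$. This fails for large $x_0$.

(b) Let $X$ consist of the non-decreasing sequences in $\{0,1\}$, and let $\varphi(x)=-x_0\log2$. Then $1\le L^n\one\le2$. The open set $[1]$ is mapped to itself, so $T$ is not topologically mixing.
\end{example}

\section{Densities with prescribed cumulants}

Let $\bbD$ be the open unit disc. Let $\cO$ be the space of holomorphic functions on $\bbD$ which vanish at $0$ and are real on $(-1,1)$. Write $|\Psi|_\bbD:=\sup_\bbD|\Psi|$ and
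\[
\cC(Q,m):=\{\Psi\in\cO:\ |\Psi|_\bbD\le Qm,\ \Psi''(0)\ge m\}.
\]
The saddle point method shows that, near the origin, such a function is a cumulant generating function up to an exponentially small error.

\begin{lemma}\label{lem:density}
For every $Q\ge1$ there exist $\delta,\gamma\in(0,1/2)$ and $m_*$ with the following property. To each $\Psi\in\cC(Q,m)$ with $m\ge m_*$ one can assign, measurably in $\Psi$, a probability density $p_\Psi$ supported in $[-2Qm,2Qm]$ such that
\begin{gather}
\Big|p_\Psi(y)-\frac1{2\pi}\int_{-\delta}^\delta e^{\Psi(it)-ity}\,dt\Big|\le e^{-\gamma m}\qquad(y\in\bbR),\label{eq:dens}\\
\int e^{zy}p_\Psi(y)\,dy=e^{\Psi(z)+\epsilon(z)}\qquad(|z|<\delta),\label{eq:mgf}
\end{gather}
where $\epsilon$ is holomorphic, $\epsilon(0)=0$ and $|\epsilon|\le e^{-\gamma m}$.
\end{lemma}

\begin{proof}
By Cauchy's estimates, $|\Psi'(0)|\le Qm$ and $v:=\Psi''(0)\in[m,2Qm]$. Subtracting $z\Psi'(0)$ from $\Psi$ corresponds to translating the density. So we may assume that $\Psi'(0)=0$ and $|\Psi|_\bbD\le2Qv$, and look for a density supported in $[-Qm,Qm]$.

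We have $|\Psi'''|\le96Qv$ for $|z|\le1/2$. With $b:=1/(400Q)$, this gives $|\Psi''-v|\le v/2$ for $|z|\le2b$. Hence, for $z=r+it$ with $|r|,|t|\le b$,
\begin{equation}\label{eq:taylor}
|\Psi(z)|\le v|z|^2,\qquad\Psi(r)\ge0,\qquad\operatorname{Re}\Psi(z)\le\Psi(r)-vt^2/4 .
\end{equation}
Set $\kappa:=b/8$, $L:=\kappa v\le Qm$ and $\delta:=\kappa/8$. For $|\theta|\le2\kappa$, let $\Gamma_\theta$ be the polygonal path through $-ib$, $\theta-ib$, $\theta+ib$, $ib$. Define the real function
\[
q(y):=\frac1{2\pi}\int_{-b}^be^{\Psi(it)-ity}\,dt=\frac1{2\pi i}\int_{\Gamma_\theta}e^{\Psi(w)-wy}\,dw .
\]
If $\theta y\ge0$, then \eqref{eq:taylor} bounds the integrand on the horizontal sides of $\Gamma_\theta$ by $e^{4\kappa^2v-b^2v/4}=e^{-12\kappa^2v}$.

\smallskip
\emph{(1) Tails.} For $|y|\ge L$ take $\theta=\frac\kappa2\operatorname{sgn}y$. By \eqref{eq:taylor},
\begin{equation}\label{eq:tail}
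|e^{\Psi(w)-wy}|\le e^{-\kappa^2v/4}\qquad\text{on all of }\Gamma_\theta,
\end{equation}
and so $|q(y)|\le e^{-\kappa^2v/4}$.

\smallskip
\emph{(2) Positivity.} For $|y|\le L$ choose $\theta$ with $\Psi'(\theta)=y$. Then $|\theta|\le2\kappa$ and $\theta y\ge0$. The vertical side contributes $e^{\Psi(\theta)-\theta y}\ge e^{-2\kappa^2v}$ times
\[
\frac1{2\pi}\int_{-b}^be^{\Psi(\theta+it)-\Psi(\theta)-it\Psi'(\theta)}\,dt=(2\pi\Psi''(\theta))^{-1/2}+O(1/v).
\]
Indeed, this integrand differs from $e^{-\Psi''(\theta)t^2/2}$ by $O(v|t|^3e^{-vt^2/4})$. For large $m$ the vertical side dominates the horizontal ones, so $q>0$ on $[-L,L]$.

\smallskip
\emph{(3) The Laplace transform.} For $|z|\le\delta$, Fubini's theorem gives
\[
\int_{-L}^Le^{zy}q(y)\,dy=\frac1{2\pi i}\int_{\Gamma_{\kappa/2}}e^{\Psi(w)}\,\frac{e^{(w-z)L}-e^{-(w-z)L}}{w-z}\,dw .
\]
In the term containing $e^{(w-z)L}$, move the path to $\Gamma_{-\kappa/2}$. This produces the residue $e^{\Psi(z)}$. On both paths $|w-z|\ge\kappa/4$, and $|e^{\pm zL}|\le e^{\kappa^2v/8}$. By \eqref{eq:tail} with $y=\pm L$, the two remaining integrals are $O(e^{-\kappa^2v/8})$. As $|e^{\Psi(z)}|\ge e^{-\kappa^2v/64}$, we obtain
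\[
\int_{-L}^Le^{zy}q(y)\,dy=e^{\Psi(z)}\big(1+O(e^{-\kappa^2v/16})\big).
\]

Let $p_\Psi$ be $q\one_{[-L,L]}$ divided by its integral. The last estimate gives \eqref{eq:mgf} for small $\gamma$ and large $m_*$. Its case $z=0$, together with step (1) and $|q|\le1$, gives $|p_\Psi-q|\ll e^{-\kappa^2v/16}$ on $\bbR$. Finally, the range $\delta\le|t|\le b$ contributes at most $e^{-\delta^2v/4}$ to $q$. This proves \eqref{eq:dens} after decreasing $\gamma$.
\end{proof}

\section{Reduction to independent increments}

We need the one-dimensional case of a theorem of G\"otze and Zaitsev. A random variable $\xi$ belongs to the class $\mathcal A(\tau)$ if $\log\E e^{z\xi}$ is defined and holomorphic for $|z|<1/\tau$, and its third derivative is bounded there by $\tau\Var\xi$ in modulus. Let $\log^*x:=\max\{1,\log x\}$.

\begin{theorem}[{\cite[Theorem 1.1]{GZ}}]\label{thm:GZ}
There are absolute constants $c_1,c_2,c_3>0$ such that the following holds for $0<\tau\le c_1$. Let $\xi_1,\dots,\xi_n\in\mathcal A(\tau)$ be independent and centred, with variance $1$. Suppose that the law of each $\xi_j$ is the convolution of some law with the centred Gaussian law of variance $b^2$, where $b^2\ge2^{10}\tau^2\log^*(1/\tau)$. Then $(\xi_j)$ can be coupled with independent standard Gaussian variables $(N_j)$ so that
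\[
\E\exp\Big(\frac{c_2}\tau\max_{l\le n}\Big|\sum_{j\le l}(\xi_j-N_j)\Big|\Big)\le e^{c_3\log^*n}.
\]
\end{theorem}

Call a finite or infinite sequence of random variables $(D_j)_{j\ge0}$ \emph{logarithmic} if $\E e^{c|D_j|}\le(j+2)^C$ for some $c,C>0$ and all $j$. Sums of two logarithmic sequences are logarithmic, and so are running maxima, with constants depending only on the original ones. By the Borel--Cantelli lemma, a logarithmic sequence is almost surely $O(\log j)$.

\begin{proposition}\label{prop:core}
Consider a sequential system and $A\ge1$. Let $\Lambda_k\in\cO$ satisfy $\Lambda_0=0$ and $\Lambda_k'(0)=0$, and let $R_k(x,\cdot)\in\cO$ depend measurably on $x\in X_k$. Put $V_k:=\Lambda_k''(0)$ and $\rho_k:=|R_k(x_k,\cdot)|_\bbD$. Suppose that for all $k\le l$ and $z\in\bbD$,
\begin{gather}
\E\big(e^{z(S_l-S_k)+R_k(x_k,z)}\mid x_l\big)=e^{\Lambda_l(z)-\Lambda_k(z)+R_l(x_l,z)},\label{eq:cocycle}\\
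0\le V_{k+1}-V_k\le A,\quad|\Lambda_l-\Lambda_k|_\bbD\le A(1+V_l-V_k),\quad\E e^{2\rho_k}\le A.\label{eq:bounds}
\end{gather}
Then there exist deterministic times $0=k_{-1}<k_0<k_1<\dots$, a sequence which ends with the value $\infty$ if $(V_k)$ is bounded, such that
\begin{equation}\label{eq:times}
V_{k_{j-1}}\ge j,\qquad V_k-V_{k_{j-1}}\ll\log(j+2)\quad\text{for finite }k\in[k_{j-1},k_j].
\end{equation}
Moreover, an extension of $(X_0,\mu_0)$ carries a standard Brownian motion $B$ such that the variables $D_j:=S_{k_j}-S_{k_0}-B(V_{k_j})$, defined for $j\ge0$ with $k_j<\infty$, have the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $V_k\to\infty$, then $D_j=O(\log j)$ a.s.
\item If $\rho_k\le A$ for all $k$, then $(D_j)$ is logarithmic.
\end{enumerate}
The constants in \eqref{eq:times} and in {\rm(ii)} depend only on $A$.
\end{proposition}

\begin{proof}
Let $Q:=8A$, take $\delta,\gamma,m_*$ from Lemma~\ref{lem:density}, and set $K:=2^{11}Q^2/\gamma$. Let $H\ge\max\{m_*,2A\}$ be a constant, to be chosen large in terms of $A$. In steps (2)--(4), implied constants depend on $A$ but not on $H$.

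\smallskip
\emph{(1) Blocks.} Set $m_j:=2^iH$ for $2^{2^i}\le j+2<2^{2^{i+1}}$, where $i\ge0$. Then
\[
\tfrac H2\log_2(j+2)\le m_j\le H\log_2(j+2),\qquad m_j\le m_{j+1}\le2m_j .
\]
We take $H$ so large that $\sum_je^{-\gamma m_j/16}\le1$. Define
\[
t_j:=2K\sum_{l<j}m_l,\qquad k_j:=\inf\{k:V_k\ge t_j+2m_j\},\qquad w_j:=V_{k_j}-t_j .
\]
From now on we only use indices for which the times involved are finite. By \eqref{eq:bounds}, $2m_j\le w_j\le2m_j+A$. Hence the $k_j$ increase strictly, \eqref{eq:times} holds, and $|w_{j+1}-w_j|\le3m_j$.

\smallskip
\emph{(2) The auxiliary variables.} For $x\in X_{k_j}$ let
\[
\Psi_{j,x}(z):=\begin{cases}w_jz^2/2+R_{k_j}(x,z)&\text{if }|R_{k_j}(x,\cdot)|_\bbD\le m_j/2,\\ w_jz^2/2&\text{otherwise.}\end{cases}
\]
By Cauchy's estimate, $\Psi_{j,x}\in\cC(Q,m_j)$. Let $p_{j,x}$ be the density given by Lemma~\ref{lem:density}, and let $\nu_j$ be the probability measure $p_{j,x}(\eta)\,d\eta\,d\mu_{k_j}(x)$ on $X_{k_j}\times\bbR$. Under $\nu_j$ we have $|\eta|\le2Qm_j$.

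Next, let
\[
\Theta_j(z):=\Lambda_{k_{j+1}}(z)-\Lambda_{k_j}(z)+(w_j-w_{j+1})z^2/2 .
\]
Then $\Theta_j'(0)=0$ and $\Theta_j''(0)=t_{j+1}-t_j=2Km_j$. By \eqref{eq:bounds}, $|\Lambda_{k_{j+1}}-\Lambda_{k_j}|_\bbD\le6AKm_j$, and therefore $\Theta_j-Km_jz^2/2\in\cC(Q,Km_j)$. Let $\xi_j^0$ have the corresponding density, with error term $\epsilon$ in \eqref{eq:mgf}. Let $G_j$ be an independent Gaussian variable with mean $-\epsilon'(0)$ and variance $Km_j-\epsilon''(0)$, and set $\xi_j:=\xi_j^0+G_j$. For large $H$,
\begin{equation}\label{eq:xi}
\begin{gathered}
\E\xi_j=0,\qquad\Var\xi_j=2Km_j,\qquad\Var G_j\ge Km_j/2,\\
\log\E e^{z\xi_j}=\Theta_j(z)+O(e^{-\gamma m_j})\quad(|z|<\delta),\qquad\log\E e^{|\xi_j|/2}\ll m_j .
\end{gathered}
\end{equation}
The last bound holds because $|\xi_j^0|\le2QKm_j$.

\smallskip
\emph{(3) The coupling.} Fix $j$ and abbreviate $m=m_j$, $x=x_{k_j}$, $x'=x_{k_{j+1}}$, $\rho=\rho_{k_j}$ and $\rho'=\rho_{k_{j+1}}$. Both $x'$ and $U:=S_{k_{j+1}}-S_{k_j}$ are functions of $x$. We compare the laws, given $x'$, of
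\[
Y:=\eta+U\qquad\text{and}\qquad Y':=\eta'+\xi_j,
\]
where $(x,\eta)\sim\nu_j$, $(x',\eta')\sim\nu_{j+1}$, and $\xi_j$ is independent of $(x',\eta')$. By \eqref{eq:dens}, their conditional densities $q$ and $q'$ satisfy, uniformly in $y$,
\begin{align*}
q(y)&=\frac1{2\pi}\int_{-\delta}^\delta\E\big(e^{\Psi_{j,x}(it)+itU}\mid x'\big)\,e^{-ity}\,dt+O(e^{-\gamma m}),\\
q'(y)&=\frac1{2\pi}\int_{-\delta}^\delta e^{\Psi_{j+1,x'}(it)}\,\E\big(e^{it\xi_j}\big)\,e^{-ity}\,dt+O(e^{-\gamma m}).
\end{align*}
If $\rho'\le m/2$, then \eqref{eq:cocycle} and the definition of $\Theta_j$ give
\[
\E\big(e^{-w_jt^2/2+R_{k_j}(x,it)+itU}\mid x'\big)=e^{\Psi_{j+1,x'}(it)+\Theta_j(it)} .
\]
The left side differs from the conditional expectation in $q$ by at most $2r(x')$, where $r(x'):=\E(e^\rho\one_{\rho>m/2}\mid x')$. The right side differs from $e^{\Psi_{j+1,x'}(it)}\E e^{it\xi_j}$ by $O(e^{-\gamma m})$; this follows from \eqref{eq:xi}, since the latter product is bounded by \eqref{eq:mgf}. Thus $|q-q'|\ll e^{-\gamma m}+r(x')$ when $\rho'\le m/2$. By \eqref{eq:xi} and $|\eta'|\le4Qm$, we also have $\int_{|y|>m^2}q'\ll e^{-m}$. Therefore
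\begin{equation}\label{eq:tv}
\int(q'-q)_+\,dy\ll m^2\big(e^{-\gamma m}+r(x')\big)+\one_{\rho'>m/2}.
\end{equation}

We now pass from $(x',\eta')$ to $(x,\eta)$ by three random choices.
\begin{enumerate}[label=(\alph*)]
\item Draw $\xi_j$ independently and set $Y':=\eta'+\xi_j$.
\item Set $Y:=Y'$ with probability $\min\{1,q(Y')/q'(Y')\}$. Otherwise draw $Y$ with density proportional to $(q-q')_+$.
\item Draw $(x,\eta)$ from $\nu_j$, conditioned on $x$ having image $x'$ and on $\eta+U=Y$.
\end{enumerate}
If $(x',\eta')\sim\nu_{j+1}$, then $Y$ has conditional density $q$ given $x'$, and so $(x,\eta)\sim\nu_j$. Note that (b) and (c) use $(x',\eta',\xi_j)$ only through $(x',Y')$.

Start from $\nu_J$ and perform these steps for $j=J-1,\dots,0$. The resulting laws are consistent in $J$, so Kolmogorov's theorem yields a process $(x_{k_j},\eta_j,\xi_j)_j$. The $\xi_j$ are independent by construction. Drawing $x_0$ from its conditional law given $x_{k_0}$ turns the process into an extension of $(X_0,\mu_0)$. Let $\cE_j$ be the value of $Y-Y'$ at step $j$. Then
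\begin{equation}\label{eq:cohom}
S_{k_j}-S_{k_0}=\sum_{l<j}\xi_l+\eta_j-\eta_0+\sum_{l<j}\cE_l .
\end{equation}

The left side of \eqref{eq:tv} equals $\mathbf P(\cE_j\ne0\mid x')$. By \eqref{eq:bounds}, $\E r(x')\le Ae^{-m/2}$ and $\mathbf P(\rho'>m/2)\le Ae^{-m}$. Hence $\mathbf P(\cE_j\neq0)\le e^{-\gamma m_j/2}$ for large $H$. So almost surely only finitely many $\cE_j$ are non-zero.

\smallskip
\emph{(4) An exponential moment for the defects.} In this step assume that $\rho_k\le A$ for all $k$. Then $\rho,\rho'\le m/2$, so \eqref{eq:tv} gives $\mathbf P(\cE_j\ne0\mid x')\le e^{-\gamma m/2}$ a.s. By \eqref{eq:cocycle}, $\E(e^{\pm U/2}\mid x')\le e^{2A+6AKm}$. Since $\cE_j=\eta-\eta'+U-\xi_j$, the Cauchy--Schwarz inequality and \eqref{eq:xi} give $\E(e^{|\cE_j|/4}\mid x')\le e^{C_1m}$ with $C_1=C_1(A)\ge1$. Set $\beta:=\gamma/(128C_1)$. By the Cauchy--Schwarz and Jensen inequalities,
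\begin{equation}\label{eq:second}
\E\big((e^{\beta|\cE_j|}-1)^2\mid x'\big)\le e^{-\gamma m/4}\,e^{8\beta C_1m}=e^{-3\gamma m/16}.
\end{equation}

We need to condition on $\eta'$ as well, and for this we use the Gaussian part of $\xi_j$. Let $g(x',y)$ be the expectation of $e^{\beta|\cE_j|}-1$ when (b) and (c) are performed with $Y'=y$. Let $y,\tilde y\in[-4Qm,4Qm]$. The law of $G_j+y-\tilde y$ has a density with respect to the law of $G_j$, and the second moment of this density is
\[
e^{(y-\tilde y)^2/\Var G_j}\le e^{128Q^2m/K}=e^{\gamma m/16}.
\]
For fixed $x'$, the Cauchy--Schwarz inequality therefore gives
\[
\big(\E g(x',y+\xi_j)\big)^2\le e^{\gamma m/16}\,\E\big(g(x',\tilde y+\xi_j)^2\big).
\]
Integrate over $\tilde y$ against $p_{j+1,x'}$. By Jensen's inequality and \eqref{eq:second}, the right side becomes at most $e^{-\gamma m/8}$. Taking $y=\eta'$, we conclude that
\[
\E\big(e^{\beta|\cE_j|}\mid(x_{k_l},\eta_l,\xi_l)_{l>j}\big)\le1+e^{-\gamma m_j/16}.
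\]
The conditioning determines $\cE_l$ for all $l>j$. Integrating out $\cE_0,\cE_1,\dots$ in turn, we obtain
\begin{equation}\label{eq:defects}
\E\exp\Big(\beta\sum_j|\cE_j|\Big)\le\prod_j\big(1+e^{-\gamma m_j/16}\big)\le e .
\end{equation}

\smallskip
\emph{(5) The Brownian motion.} By \eqref{eq:xi} and Cauchy's estimate on $|z|\le\delta/2$, there is $\tau_0=\tau_0(A)$ with $\xi_j\in\mathcal A(\tau_0)$. Thus $\xi_j/\sqrt{2Km_j}$ belongs to $\mathcal A(\tau_0/\sqrt{2Km_j})$. It is centred, has variance $1$, and has a Gaussian factor of variance $1/4$. For large $H$, Theorem~\ref{thm:GZ} therefore applies to each group of indices $\{j:m_j=2^iH\}$. Such a group has fewer than $2^{2^{i+1}}$ elements.

Take the product of these couplings over $i$, and glue it to the process of step (3) along $(\xi_j)$. The rescaled Gaussian variables are independent with variances $t_{j+1}-t_j$. On a further extension they are the increments $B(t_{j+1})-B(t_j)$ of a Brownian motion. By independence of the groups,
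\[
\E\exp\Big(\frac{c_2}{\tau_0}\Big|\sum_{l<j}\xi_l-B(t_j)\Big|\Big)\le\prod_{2^i\le\log_2(j+2)}e^{c_32^{i+1}}\le e^{4c_3\log_2(j+2)}.
\]
So this difference is logarithmic. The same is true of $\eta_j-\eta_0$, which is bounded by $4Qm_j$, and of $B(V_{k_j})-B(t_j)$, which is Gaussian with variance $w_j\le3m_j$. Now (i) follows from \eqref{eq:cohom} and the end of step (3), and (ii) follows from \eqref{eq:cohom} and \eqref{eq:defects}.
\end{proof}

\section{The almost sure invariance principle}

To apply Proposition~\ref{prop:core}, we must bound the increments of $\Lambda_k$ by those of the variance, however slowly it grows. Related bounds were obtained in \cite{DH} from a complex Perron--Frobenius theorem. Here an energy estimate derives them from \eqref{eq:H} alone.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
All constants in this proof depend only on $A$.

\smallskip
\emph{(1) Passing to a reverse martingale.} We use regular conditional distributions. Then $\E(e^{zS_n}\mid x_n)$ is entire in $z$, and outside a null set \eqref{eq:H} holds for all $|z|\le1/A$ at once. Let $\Phi_n(z):=\E e^{zS_n}$. Where $\Phi_n\ne0$, the function $h_n:=\E(e^{zS_n}\mid x_n)/\Phi_n$ has mean $1$ and is bounded by $A$, so
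\[
\chi_n:=\Phi_{n+1}/\Phi_n=\E\big(e^{zf_n(x_n)}h_n\big)=1+O(|z|).
\]
By induction, no $\Phi_n$ vanishes on a fixed disc around $0$. By the Schwarz lemma, $h_n=1+O(|z|)$ there. In particular, $g_n:=\E(S_n\mid x_n)=\partial_zh_n|_{z=0}$ is uniformly bounded.

We now use Gordin's decomposition. Let $M_n:=S_n-g_n$ and $\zeta_n:=M_{n+1}-M_n$. Then $\zeta_n$ is a uniformly bounded function of $x_n$ with $\E(\zeta_n\mid x_{n+1})=0$. Since $M_n$ is orthogonal to $g_n$,
\begin{equation}\label{eq:var}
V_n:=\E M_n^2=\sum_{k<n}\E\zeta_k^2\qquad\text{satisfies}\qquad0\le s_n^2-V_n=\E g_n^2\ll1 .
\end{equation}
Moreover, $\E(e^{zM_n}\mid x_n)=\Phi_nh_ne^{-zg_n}=\Phi_n(1+O(|z|))$.

From now on, let $\Phi_n$, $h_n$ and $\chi_n$ be defined with $M_n$ in place of $S_n$. By the last identity, $h_n$ and $\chi_n$ are still $1+O(|z|)$ on a fixed disc. After multiplying all $f_k$ by a small constant, we may assume that
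\[
|\zeta_n|\le1,\qquad|h_n-1|\le\tfrac12,\qquad|\chi_n-1|\le\tfrac12\qquad\text{for }z\in\bbD .
\]
Set $R_n:=\log h_n$ and $\Lambda_n:=\sum_{k<n}\log\chi_k$. Then $e^{\Lambda_n}=\Phi_n$, so $\Lambda_n'(0)=0$ and $\Lambda_n''(0)=V_n$. Also $|R_n|\le1$, and \eqref{eq:cocycle} holds for $(M_n)$ by the tower property.

\smallskip
\emph{(2) The energy estimate.} Fix $z\in\bbD$ and put
\[
\bar h_n:=\E(h_n\mid x_{n+1}),\quad d_n:=\|h_n-\bar h_n\|_2,\quad\sigma_n:=\|\zeta_n\|_2,\quad\epsilon_n:=\sigma_nd_n+2\sigma_n^2 .
\]
Since $\chi_nh_{n+1}=\E(e^{z\zeta_n}h_n\mid x_{n+1})$ and $\E(\zeta_n\mid x_{n+1})=0$,
\[
\chi_nh_{n+1}-\bar h_n=\E\big(z\zeta_n(h_n-\bar h_n)+(e^{z\zeta_n}-1-z\zeta_n)h_n\mid x_{n+1}\big).
\]
The right side has $L^1$-norm at most $\epsilon_n$. Taking expectations gives $|\chi_n-1|\le\epsilon_n$, and then $\|h_{n+1}-\bar h_n\|_1\le3\epsilon_n$. As $|h_{n+1}|+|\bar h_n|\le3$,
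\[
\|h_{n+1}\|_2^2\le\|\bar h_n\|_2^2+9\epsilon_n=\|h_n\|_2^2-d_n^2+9\epsilon_n .
\]
On the other hand, $10\epsilon_n\le d_n^2+45\sigma_n^2$. Hence
\[
|\chi_n-1|\le\epsilon_n\le\|h_n\|_2^2-\|h_{n+1}\|_2^2+45\sigma_n^2 .
\]
Summing over $k\le n<l$ and using $|\log\chi_n|\le2|\chi_n-1|$, we get $|\Lambda_l-\Lambda_k|_\bbD\le90(1+V_l-V_k)$. So part (ii) of Proposition~\ref{prop:core} applies to $(M_n)$. Let $k_j$, $B$ and $D_j$ be as given there.

\smallskip
\emph{(3) Inside the blocks.} For fixed $l$, the differences $M_l-M_i$ form a martingale as $i$ decreases. We apply Doob's $L^2$-inequality, and then \eqref{eq:cocycle} with $z=\pm1/2$, to get
\[
\E\max_{k\le i\le l}e^{|M_l-M_i|/2}\le4\,\E e^{|M_l-M_k|/2}\ll e^{90(V_l-V_k)} .
\]
Together with \eqref{eq:times} and the reflection principle, this shows that
\[
O_j:=\sup\big\{|M_k-M_{k_{j-1}}|+|B(V_k)-B(V_{k_{j-1}})|:\ k_{j-1}\le k\le k_j,\ k<\infty\big\}
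\]
is logarithmic. Given $n$, choose $J$ with $k_{J-1}\le n<k_J$. Then $J\le V_n\le s_n^2$ and
\[
\max_{l\le n}|S_l-B(V_l)|\le\sup_l\|g_l\|_\infty+\max_{0\le j<J}|D_j|+2\max_{j\le J}O_j,
\]
where an empty maximum is $0$. The right side is logarithmic in $J$.

Set $Z_k:=B(V_{k+1})-B(V_k)$. We obtain \eqref{eq:as}, and also the second estimate in \eqref{eq:main} with $(2+s_n^2)^C$ on the right. Jensen's inequality removes the exponent $C$ at the cost of a smaller $c$. The first estimate in \eqref{eq:main} is \eqref{eq:var}.
\end{proof}

Condition \eqref{eq:H} follows from uniform contraction by the perturbation argument of Nagaev and Guivarc'h; see \cite{DH,HK} for fuller sequential versions. Let $P_k$ denote the transfer operators of a sequential system, so that $\E(g(x_k)\mid x_{k+1})=P_kg(x_{k+1})$.

\begin{lemma}\label{lem:perturb}
Suppose that there are constants $C,N$ and Banach spaces $\mathcal B_k$ of complex functions on $X_k$ with the following properties.
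\begin{enumerate}[label={\rm(\roman*)}]
\item $\|g\|_\infty\le\|g\|$ and $\|gg'\|\le C\|g\|\|g'\|$ for all $g,g'\in\mathcal B_k$.
\item The functions $\one$ and $f_k$, and the operator $P_k:\mathcal B_k\to\mathcal B_{k+1}$, have norm at most $C$.
\item $\|P_{k+N-1}\cdots P_kg\|\le\|g\|/2$ whenever $\mu_k(g)=0$.
\end{enumerate}
Then \eqref{eq:H} holds with $A$ depending only on $C$ and $N$.
\end{lemma}

\begin{proof}
Let $P_{k,z}g:=P_k(e^{zf_k}g)$, so that $\E(e^{zS_n}\mid x_n)=P_{n-1,z}\cdots P_{0,z}\one(x_n)$. Suppose that $\mu_k(g)=0$, $\|g\|\le1$, $l\le N$ and $|z|\le1$. Then
\[
P_{k+l-1,z}\cdots P_{k,z}(\one+g)=\one+P_{k+l-1}\cdots P_kg+r,\qquad\|r\|\ll|z| .
\]
For small $|z|$, this equals $(1+\mu_{k+l}(r))(\one+\tilde g)$, where $\mu_{k+l}(\tilde g)=0$ and $\|\tilde g-P_{k+l-1}\cdots P_kg\|\ll|z|$. So on a fixed disc we have $\|\tilde g\|_\infty\le2$, and also $\|\tilde g\|\le1$ if $l=N$. Starting from $g=0$ and proceeding in steps of length $N$, we find that $|\E(e^{zS_n}\mid x_n)|\le3|\E e^{zS_n}|$ for all $n$.
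\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Write $\omega=i_1i_2\dots$ and let $\theta$ be the shift. With the measures from \eqref{eq:limit}, set $\mu_k:=\mu_{[\omega]_k,\theta^k\omega}$ and $P_k:=\bbP_{[\omega]_k}^{i_{k+1}}$. Then $\mu_0=\mu_\omega$, and $P_k^*\mu_{k+1}=\mu_k$ by \eqref{eq:iter} and \eqref{eq:limit}. Moreover, $P_k(g\cdot g'\circ T_{i_{k+1}})=g'P_kg$ for bounded measurable $g,g'$. Hence $T_{i_{k+1}}$ maps $\mu_k$ to $\mu_{k+1}$, with transfer operator $P_k$.

We check the hypotheses of Lemma~\ref{lem:perturb} for $\mathcal B_k=\cH_\alpha$. The $P_k$ are uniformly bounded by Lemma~\ref{lem:local}. A function with mean zero satisfies $\|g\|\le2\oD(g)$. So Theorem~\ref{thm:A} gives $\|P_{k+N-1}\cdots P_kg\|\le2s^N\|g\|$ whenever $N\ge n_0$ and $\mu_k(g)=0$. Thus \eqref{eq:H} holds with a constant independent of $\omega$, and Theorem~\ref{thm:C} applies.
\end{proof}

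The logarithm is unavoidable, for the reason underlying the Erd\H os--R\'enyi law.

\begin{proposition}\label{prop:optimal}
Let $S_0=0$ and $|S_{n+1}-S_n|\le A$. Let $(Z_k)$ be independent centred Gaussian variables on the same space with $\limsup n^{-1}\sum_{k<n}\E Z_k^2>0$. Then there is $\varepsilon>0$ such that
\[
\limsup_{n\to\infty}\frac1{\log n}\Big|S_n-\sum_{k<n}Z_k\Big|\ge\varepsilon\quad\text{a.s.}
\]
\end{proposition}

\begin{proof}
Fix $\kappa>0$ such that $\sum_{k<n}\E Z_k^2\ge\kappa n$ for infinitely many $n$. Let $\Omega_n$ be the event that $\max_{l\le n}|S_l-\sum_{k<l}Z_k|\le\varepsilon\log n$. By Fatou's lemma, it suffices to show that $\mathbf P(\Omega_n)\to0$ along these $n$.

Put $L:=\lceil2\varepsilon\log n\rceil$ and split $[0,n)$ into at most $2n/L$ intervals of length at most $L$. The sums of the $Z_k$ over these intervals are independent, and on $\Omega_n$ each is at most $(A+1)L$ in modulus. If one of them has variance at least $\sqrt n$, then $\mathbf P(\Omega_n)\ll Ln^{-1/4}$. Otherwise at least $\kappa\sqrt n/2$ of them have variance at least $\kappa L/4$. Each of these exceeds $(A+1)L$ with probability at least $e^{-CL}$, where $C=C(A,\kappa)$. For small $\varepsilon$ and large $n$ this is at least $n^{-1/4}$, and so $\mathbf P(\Omega_n)\le\exp(-\kappa n^{1/4}/2)$.
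\end{proof}

\section{Applications}

\subsection{Piecewise expanding maps}
Lemma~\ref{lem:perturb} is not tied to H\"older norms. In the setting of \cite[Section 2]{DH}, the transfer operators of the equivariant measures $\mu_j=h_j\,dm_j$ are uniformly bounded on algebras of functions of bounded variation. By the Perron--Frobenius theorem stated there, they contract functions of mean zero exponentially fast. Hence \eqref{eq:main} and \eqref{eq:as} hold in that setting too, with respect to $\mu_0$, for centred observables with uniformly bounded norms. This covers sequences of piecewise expanding interval maps with the covering property.

\subsection{Non-uniformly expanding maps}\label{sec:tower}
We recall the setting of \cite{CDKM,Y}. Let $T$ be a measurable map of a bounded, complete and separable metric space. Let $Y$ be a closed subset with a probability measure $m$ and an at most countable partition $\{Y_i\}$. Let $\tau:Y\to\mathbb N$ take a constant value $\tau_i$ on $Y_i$, and suppose that $F:=T^\tau$ maps each $Y_i$ bijectively onto $Y$, up to null sets. Write $y_i$ for the preimage of $y$ in $Y_i$, and $J_i$ for the Jacobian of $y\mapsto y_i$ with respect to $m$. The map $T$ is \emph{non-uniformly expanding} if there are $\lambda<1$ and $C,\alpha>0$ such that, for all $y,y'\in Y$, all $i$ and $0\le k\le\tau_i$,
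\begin{gather*}
d(y_i,y_i')\le\lambda d(y,y'),\qquad d(T^ky_i,T^ky_i')\le Cd(y,y'),\\
|\log J_i(y)-\log J_i(y')|\le Cd(y,y')^\alpha .
\end{gather*}
We assume that $m(\tau>n)$ decays exponentially.

The map $F$ is Gibbs--Markov with full branches, and we use the following standard facts \cite{AD,Y}. It preserves a probability measure $\mu_Y$ with $d\mu_Y/dm\asymp1$, whose transfer operator has the form $Pg(y)=\sum_ip_i(y)g(y_i)$. Let $\mathcal B$ be the Banach algebra of Lipschitz functions for the metric $\vartheta^{n(y,y')}$, where $n(y,y')$ is the separation time under $F$ and $\vartheta<1$ is close to $1$. Then $\|p_i\|_{\mathcal B}\ll m(Y_i)$, and $1$ is a simple, isolated eigenvalue of $P$ on $\mathcal B$.

The tower map $\hat T$ on $\{(y,\ell):0\le\ell<\tau(y)\}$ raises $\ell$ by one, except that it sends $(y,\tau(y)-1)$ to $(Fy,0)$. It preserves the normalised product $\hat\mu$ of $\mu_Y$ and counting measure. The invariant measure $\mu$ of $T$ is the image of $\hat\mu$ under the semiconjugacy $(y,\ell)\mapsto T^\ell y$.

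\begin{proof}[Proof of Theorem~\ref{thm:D}]
Lift $f$ to the tower and let $\Phi(y):=S_{\tau(y)}(y)$. The function $y\mapsto\Phi(y_i)$ has norm $O(\tau_i)$ in $\mathcal B$. By the exponential tail,
\[
P_{z,w}g:=P(e^{z\Phi-w\tau}g)
\]
defines a family of operators on $\mathcal B$ which is holomorphic near $(0,0)$. It has a holomorphic eigenvalue $\chi(z,w)$ and eigenfunction $g_{z,w}$ with $\chi(0,0)=1$, $g_{0,0}=\one$ and $\int g_{z,w}\,d\mu_Y=1$. Both are real for real parameters. At the origin,
\[
\partial_z\chi=\int\Phi\,d\mu_Y=0,\qquad\partial_w\chi=-\int\tau\,d\mu_Y\ne0 .
\]
The implicit function theorem gives a holomorphic $\Lambda$, real on the real axis, with $\chi(z,\Lambda(z))=1$ and $\Lambda(0)=\Lambda'(0)=0$. Define
\[
R((y,\ell),z):=\log g_{z,\Lambda(z)}(y)+zS_\ell(y)-\ell\Lambda(z).
\]
For an orbit $(x_k)$ of $\hat T$ with $x_0\sim\hat\mu$, we claim that
\begin{equation}\label{eq:tower}
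\E\big(e^{zf(x_0)+R(x_0,z)-R(x_1,z)}\mid x_1\big)=e^{\Lambda(z)} .
\end{equation}
If $x_1=(y,\ell)$ with $\ell\ge1$, then $x_0=(y,\ell-1)$ and the identity is immediate. If $\ell=0$, it is the equation $P_{z,\Lambda(z)}g_{z,\Lambda(z)}=g_{z,\Lambda(z)}$.

Near $z=0$ we have $|R((y,\ell),z)|\ll|z|(1+\ell)$, and $\ell$ has an exponential tail under $\hat\mu$. After multiplying $f$ by a small constant, we may therefore assume that $\Lambda$ and $R(x,\cdot)$ belong to $\cO$, that $|\Lambda|_\bbD<\infty$, and that $\exp(4|R(x,\cdot)|_\bbD)$ is $\hat\mu$-integrable.

Let $\psi:=\partial_zR(\cdot,0)$ and $\zeta:=f+\psi-\psi\circ\hat T$. Differentiating \eqref{eq:tower} at $0$ gives $\E(\zeta(x_0)\mid x_1)=0$. Differentiating twice and taking expectations gives $\Lambda''(0)=\int\zeta^2\,d\hat\mu$. Since
\[
S_n=\sum_{k<n}\zeta(x_k)+\psi(x_n)-\psi(x_0),
\]
the limit $\sigma^2$ exists and equals $\Lambda''(0)$.

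If $\sigma=0$, then $S_n=\psi(x_n)-\psi(x_0)$. This is $O(\log n)$ almost surely, because $\psi$ has an exponential moment.

If $\sigma>0$, take $\Lambda_k:=k\Lambda$ and $R_k:=R$, so that $V_k=\sigma^2k$. Iterating \eqref{eq:tower} gives \eqref{eq:cocycle}, and \eqref{eq:bounds} holds for large $A$. By part (i) of Proposition~\ref{prop:core}, $S_{k_j}=B(\sigma^2k_j)+O(\log j)$ almost surely. By \eqref{eq:times}, $k_j-k_{j-1}\ll\log(j+2)$. Hence $S_k$ varies by $O(\log j)$ for $k\in[k_{j-1},k_j]$, as $f$ is bounded. The oscillation of $B(\sigma^2k)$ on this interval is logarithmic by the reflection principle. Since $j\le k_{j-1}$, the theorem follows.
\end{proof}

\end{document}
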